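\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gap}{Gap}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem*{claim}{Claim}
\newtheorem*{case}{Case}

\title{About the Gaps between Log Canonical Thresholds and an Application to Finite Determinacy}
\author{Claude}
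\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the log canonical thresholds of holomorphic functions in $n$ variables. By a theorem of de Fernex, Ein and Musta\c{t}\u{a}, every positive number is preceded by an interval without thresholds. Their proof gives no bound on its length. We show that below a fraction with denominator $q$ the length is at least $(2^{168} q \log_2 2q)^{-2^n}$. The exponent $2^n$ is optimal. In particular, the gap below $1$ is $2^{-\Theta(2^n)}$. This confirms the value conjectured by Koll\'ar up to a power that is independent of $n$. As an application, we obtain an explicit order of the Taylor expansion which decides whether a function is log canonical.

The proof transfers the separation of scales, which Jansen and Klein used for the integer cone, from points of a simplex to divisorial valuations.
\end{abstract}

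\section{Introduction}
Let $f \neq 0$ be the germ of a holomorphic function at $0 \in \CC^n$ with $f(0)=0$. Its \emph{log canonical threshold} is
\begin{align*}
\lct(f) = \sup \{ s>0 \mid |f|^{-2s} \text{ is integrable near } 0 \} \in (0,1].
\end{align*}
Let $\mathcal{T}_n$ be the set of these numbers. We define the \emph{gap} below $\alpha \in (0,1]$ by
\begin{align*}
\Gap_n(\alpha) = \inf \{ \alpha - c \mid c \in \mathcal{T}_n,\ c < \alpha \}.
\end{align*}
Thus $\Gap_n(1)$ measures how narrowly a hypersurface can fail to be log canonical. The following theorem was conjectured by Shokurov.

\begin{theorem}[de Fernex, Ein, Musta\c{t}\u{a} \cite{dFEM}]\label{thm-acc}
The set $\mathcal{T}_n$ contains no infinite strictly increasing sequence. Equivalently, $\Gap_n(\alpha)>0$ for every $\alpha \in (0,1]$.
\end{theorem}

The proof passes to the limit of an infinite sequence of functions, and it leaves open how small the gap can be. Let $S_1=2$ and $S_{i+1}=S_1\cdots S_i+1$ be Sylvester's sequence. Koll\'ar \cite{Kol97,Kol08} conjectured that $x_1^{S_1}+\dots+x_n^{S_n}$ is the extremal function, that is,
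\begin{align}\label{eq-kollar}
\Gap_n(1) = \frac{1}{S_{n+1}-1}.
\end{align}
This holds for $n \le 3$, where the values are $1/2$, $1/6$ and $1/42$ \cite{Kol94}. To our knowledge, no explicit lower bound valid in all dimensions was known. In this paper we determine the order of magnitude of the gap.

Our starting point is the following statement, on which the structure theorem of Jansen and Klein for the integer cone rests.

\begin{theorem}[Jansen, Klein \cite{JK}]\label{thm-jk}
If $x_0,\dots,x_d \in [0,1)$ have sum $1$, then for some integer $1<K\le 2^{2^{O(d)}}$ the fractional parts of $Kx_0,\dots,Kx_d$ have sum at most $1$.
\end{theorem}

They sort the $x_i$ and stop at the first index where the remaining tail is small compared to the product of the preceding entries. The preceding entries have an approximate period, which is bounded in terms of the product of their reciprocals, and the tail is too light to disturb it. Before that index, the product can only grow by a fixed power in each step. We find analogues of the tails and of the period for an arbitrary singularity.

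\subsection{Our results}
All logarithms are to base $2$. For positive integers $n,q$ let
\begin{align*}
\eps(n,q) = \big(2^{168}\, q \log (2q)\big)^{-2^n}.
\end{align*}

\begin{theorem}\label{thm-main}
If $\alpha\in(0,1]$ and $q\alpha$ is an integer, then $\Gap_n(\alpha) \ge \eps(n,q)$.
\end{theorem}

In Section \ref{sec-lower} we recall the standard examples. They show that the exponent $2^n$ cannot be lowered.

\begin{theorem}\label{thm-lower}
For all $n,q$ we have $\Gap_n(1/q) \le (q(q+1))^{-2^{n-1}}$. Furthermore,
\begin{align*}
(S_{n+1}-1)^{-336} \le \Gap_n(1) \le (S_{n+1}-1)^{-1}.
\end{align*}
\end{theorem}

Hence $\Gap_n(1)=2^{-\Theta(2^n)}$, and $\Gap_n(1/q)=q^{-2^n+o(1)}$ for fixed $n$. We do not prove the exact equality \eqref{eq-kollar}, and we have not optimized the constants.

The main theorem follows from a structure theorem, which says that a threshold is approximated \emph{from below} by simple fractions on $n+1$ scales. We write $\varphi$ for Euler's function and put $L_k = 8^{(k+1)^3}$.

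\begin{theorem}\label{thm-structure}
Let $f\in\CC[x_1,\dots,x_n]$ have an isolated singularity at $0$ with $c=\lct(f)<1$. There are numbers $c=\tau_1>\dots>\tau_n>\tau_{n+1}=0$ and, for every $0\le k\le n$, a rational number $c_k$ with denominator $D_k$ such that
\begin{enumerate}
\item $c - L_k\tau_{k+1} \le c_k \le c$,
\item $\varphi(D_k) \le L_k/(\tau_1\cdots\tau_k)$.
\end{enumerate}
\end{theorem}

Note that $L_k$ does not depend on $n$. This is the reason why the power in Theorem \ref{thm-lower} is an absolute constant. Our proof uses neither Theorem \ref{thm-acc} nor the minimal model program.

As a consequence, log canonicity is determined by an explicit finite part of the Taylor series, even for non-isolated singularities.

\begin{corollary}\label{cor-jet}
Let $\alpha$ and $q$ be as in Theorem \ref{thm-main}. If two germs $f,g$ agree modulo $(x_1,\dots,x_n)^d$ with $d>n/\eps(n,q)$, then $\lct(f)\ge\alpha$ if and only if $\lct(g)\ge\alpha$.
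\end{corollary}

The bound also extends to the local complete intersections considered in \cite{dFEM}.

\begin{corollary}\label{cor-lci}
Let $\alpha$ and $q$ be as in Theorem \ref{thm-main}, and let $V$ be a log canonical local complete intersection of dimension $n$. If an effective Cartier divisor on $V$ has threshold $c<\alpha$ at a point, then $\alpha-c\ge\eps(2n,q)$.
\end{corollary}

\subsection{Related results}
Hacon, McKernan and Xu \cite{HMX} extended Theorem \ref{thm-acc} to all log canonical pairs, again without explicit constants. For surfaces, optimal gaps were found by Liu and Shokurov \cite{LS}, and He and Shokurov \cite{HS} recently gave an algorithm for hyperstandard coefficients. For lattice simplices, approximation arguments close to Theorem \ref{thm-jk} go back to Hensley \cite{Hen} and to Lagarias and Ziegler \cite{LZ}. Sharp bounds in terms of Sylvester's sequence are due to Averkov, Kr\"umpelmann and Nill \cite{AKN}.

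The closest geometric work is by Jiao \cite{Jiao} and by Bie, Du and Yu \cite{BDY}. The latter prove an interpolation inequality for $\epsilon$-lc pairs of Fano type with the optimal exponent $2^n-1$ and an unspecified constant depending on $n$. These authors restrict a valuation along a projection and study thresholds over the resulting discrete valuation ring. We take over this viewpoint. Their estimates start from a divisor of bounded degree, whereas we first have to construct equations of bounded degree.

That construction combines Viehweg's fibre product trick \cite{Vie} with a count in the spirit of Helmke's multiplicity bound \cite{Hel}. It is modelled on the positivity of direct images \cite{Ber}. In Section \ref{sec-denominators} we use the vanishing argument behind the Koll\'ar--Shokurov connectedness theorem (see \cite{Kol97}) and Iomdin's device of adding a power of a coordinate \cite{Iom}.

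\section{Proof of the main theorem}
We fix a valuation $v$ that computes $\lct(f)$, and we let $\tau_i$ be the smallest value of $v$ on a wedge product of $n-i+1$ coordinate differentials. For a monomial valuation these are the tails of the sorted weights. If $\tau_{k+1}$ is much smaller than $\tau_k$, we regard the $n-k$ light variables as parameters. In the $k$ heavy variables we then construct equations of degrees about $1/\tau_1,\dots,1/\tau_k$, which can be added to $f$ without changing its value. The product of these degrees bounds a Milnor number, and hence the order of an eigenvalue of the monodromy. This order takes the place of the period in Theorem \ref{thm-jk}.

\subsection{Preliminaries}
Valuations of function fields are divisorial, that is, $w=\lambda\ord_E$ for a rational $\lambda>0$ and a prime divisor $E$ on a smooth model. For a rational $p$-form $\omega$, let $w(\omega)$ be $\lambda$ times the order of $\omega$ along $E$ as a section of $\Omega^p(\log E)$. We write $\dlog a=da/a$, and we use the same symbol for the wedge product over a tuple $a$. Then
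\begin{align*}
w(\omega+\omega')\ge\min\{w(\omega),w(\omega')\},\qquad w(\omega\wedge\omega')\ge w(\omega)+w(\omega'),\qquad w(\dlog a)\ge0 .
\end{align*}
A \emph{frame} of $w$ is a transcendence basis consisting of one element of nonzero value and of units with algebraically independent residues. The logarithmic differentials of a frame are a basis of $\Omega^1(\log E)$ at the generic point of $E$, so their wedge products have value $0$.

The restriction of $w$ to a subfield containing $\CC$ is divisorial or trivial \cite[Lemma 4.1]{BHJ}. A frame of the subfield, or any transcendence basis in the trivial case, extends to a frame of $w$. Hence the value of a form does not depend on the field in which it is computed. For a trivial restriction, all nonzero forms of the subfield have value $0$.

Let $o$ be a point of a smooth variety $X$, which we shrink whenever necessary. We say that $w$ lies \emph{over} $(X,o)$ if $w\ge0$ on $\OO_{X,o}$. It is \emph{centred} at $o$ if it is also positive on the maximal ideal $\fm$, and then it extends to the completion by continuity. The log discrepancy $A(w)>0$ is the value of a local generator of the canonical bundle. We have $\lct(f)=\min A(w)/w(f)$, and the multiplier ideal of an ideal $\fb$ is
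\begin{align*}
\JJ(\fb^s)=\{g\in\OO_{X,o}\mid w(g)+A(w)>s\,w(\fb)\text{ for all $w$ over }(X,o)\}.
\end{align*}
The values of $s$ at which it changes are the \emph{jumping numbers} of $\fb$.

Such inequalities can be checked on a resolution. Suppose that $\omega$ is a top form on a smooth variety $Y$, and that $\dv\omega+\sum s_j\dv g_j\ge-D$ for a reduced simple normal crossing (snc) divisor $D$. Then $w(\omega)+\sum s_jw(g_j)\ge0$ for every $w$ with a centre on $Y$.

\begin{theorem}[{\cite[Sections 9.1, 9.2 and 9.5]{Laz}}]\label{thm-mult}
The following statements hold on smooth varieties.
\begin{enumerate}
\item If $W\subset X$ is smooth and $F|_W\neq0$, then $\JJ((F|_W)^s)\subset\JJ(F^s)\cdot\OO_W$.
\item Multiplier ideals commute with pullback by smooth morphisms.
\item If $F$ is a general linear combination of generators of $\fb$, then $\JJ(F^s)=\JJ(\fb^s)$ for $s<1$.
\item If $\pi:Y\to X$ is projective and birational and $N$ is a $\pi$-nef $\mathbb{Q}$-divisor with snc support, then $R^1\pi_*\OO_Y(K_Y+\lceil N\rceil)=0$.
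\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{ELSV,Mal}]\label{thm-mono}
If $F$ has an isolated singularity and $s\in(0,1)$ is a jumping number of $F$, then $e^{2\pi\sqrt{-1}s}$ is an eigenvalue of the monodromy on the vanishing cohomology of $F$.
\end{theorem}

The monodromy is an integer matrix whose size is the Milnor number $\mu(F)$. So the denominator $D$ of such an $s$ satisfies $\varphi(D)\le\mu(F)$.

\begin{theorem}[\cite{DK}, see also \cite{Kol08}]\label{thm-trunc}
If two germs $f,g$ in $n$ variables agree modulo $\fm^d$, then $|\lct(f)-\lct(g)|\le n/d$.
\end{theorem}

\subsection{Separating the light variables}
Let $f$ and $c$ be as in Theorem \ref{thm-structure}. Choose $v$ over $(\CC^n,0)$ with $v(f)=1$ and $A(v)=c$. Since $c<1$ and the singularity is isolated, $v$ is centred at $0$. With $dx_I=\bigwedge_{l\in I}dx_l$ we define
\begin{align*}
\tau_i=\min\{v(dx_I)\mid |I|=n-i+1\}.
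\end{align*}
As $v(dx_l)\ge v(x_l)>0$, we have $c=\tau_1>\dots>\tau_{n+1}=0$. The light variables will be replaced by a single parameter $t$.

\begin{definition}\label{def-family}
Let $1\le k\le n$, let $T$ be a smooth curve with local parameter $t$ at a point, and let $o$ be the origin of $X=\Aff^k\times T$. Put $\vartheta=dx_1\wedge\dots\wedge dx_k\wedge\dlog t$. A \emph{$k$-family} consists of a function $f\in\OO_{X,o}$, an integer $B\ge0$ and a valuation $v$ centred at $o$ with $v(f)=1$, such that
\begin{itemize}
\item[(F1)] $w(\vartheta)+Bw(t)\ge c\,w(f)$ for all $w$ over $(X,o)$, with equality for $w=v$,
\item[(F2)] $v(dx_I\wedge\dlog t)+Bv(t)\ge\tau_i$ for all $i\le k$ and all $I\subset\{1,\dots,k\}$ with $|I|=k-i+1$,
\item[(F3)] $v(x_l)\ge\tau_k/2$ for all $l\le k$, and the \emph{slack} $\sigma=(B+1)v(t)$ is at most $2\tau_k/L_k$.
\end{itemize}
\end{definition}

These conditions are invariant under linear changes of $x_1,\dots,x_k$.

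\begin{lemma}\label{lem-family}
If $1\le k<n$ and $L_k\tau_{k+1}<\tau_k$, there is a $k$-family with $\sigma\le2\tau_{k+1}$. For $k=n$ there are families with arbitrarily small slack.
\end{lemma}
\begin{proof}
For $k=n$ take $T=\Aff^1$ and $B=0$. Extend $v$ by $v(\sum g_jt^j)=\min_j (v(g_j)+j\sigma)$ with a small rational $\sigma>0$. Then $v(dx_I\wedge\dlog t)=v(dx_I)$, and $w(\vartheta)\ge w(dx_1\wedge\dots\wedge dx_n)\ge c\,w(f)$ for all $w$. Finally $v(x_l)=v(dx_l)\ge\tau_n$, because $x_l$ belongs to a frame.

Now let $k<n$. Number the variables so that $\eta=dx_{k+1}\wedge\dots\wedge dx_n$ has value $\tau_{k+1}$. Put $K_0=\CC(x_{k+1},\dots,x_n)$ and extend $v$ to an algebraic closure of $\CC(x_1,\dots,x_n)$.

Fix $l\le k$. Some unit of $K_0(x_l)$ has a residue which is transcendental over the residue field of $K_0$. Factor it over $\overline{K_0}$ and scale every linear factor to value $0$. Then one of these factors $(x_l-\gamma_l)/b$ has transcendental residue. Together with a frame of $K_0(\gamma_l,b)$ it forms a frame of $K_0(\gamma_l,b,x_l)$. Hence
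\begin{align}\label{eq-disc}
v(x_l-\gamma_l)=v(dx_l\wedge\eta)-v(\eta)\ge\tau_k-\tau_{k+1}\ge\tau_k/2 .
\end{align}
In particular $v(\gamma_l)>0$.

Let $a$ be the tuple of the $n-k-1$ units in a frame of $K_0$. The valuation $v$ is trivial on $\Bbbk=\overline{\CC(a)}$. We use this field, which is isomorphic to $\CC$, as the new ground field. Then $\Bbbk K_0(\gamma_1,\dots,\gamma_k)$ is the function field of a smooth curve $T$, and $v$ determines a point of $T$ with a local parameter $t$. For any valuation over $\Bbbk$, the value of a form $\omega$ over $\Bbbk$ equals the value of $\omega\wedge\dlog a$ over $\CC$. To see this, compute both in a frame containing $a$.

We can write $\eta=(\text{unit})\cdot t^B\dlog t\wedge\dlog a$ with an integer $B$. Then $Bv(t)=\tau_{k+1}$, so $B\ge1$ and $\sigma\le2\tau_{k+1}$. The local ring of $X=\Aff^k\times T$ at the origin dominates that of $\CC^n$. Therefore (F1) is the inequality $A(w)\ge c\,w(f)$ on $\CC^n$, and (F2) follows from the definition of $\tau_i$. Replacing $x_l$ by $x_l-\gamma_l$ changes neither of these conditions, and it gives (F3) by \eqref{eq-disc}.
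\end{proof}

\subsection{Equations of small degree}
We fix a $k$-family and put
\begin{align*}
M=8^k,\qquad \Lambda=M^{k+1},\qquad \rho_i=\Lambda^i(B+1)\quad(0\le i\le k).
\end{align*}
Then $\rho_0+\dots+\rho_i\le2\rho_i$ and $L_k\ge8M\Lambda^k$. By (F3),
\begin{align}\label{eq-small}
\rho_k\,v(t)\le\frac{\tau_k}{4M}.
\end{align}
For $1\le i\le k$ consider the ideal $\fb_i=(x_1,\dots,x_k,t^{2\rho_i})$ and the smooth subvariety
\begin{align*}
W_i=\{x_i=t^{2\rho_i},\ x_{i+1}=\dots=x_k=0\}
\end{align*}
with the form $\vartheta_i=dx_1\wedge\dots\wedge dx_{i-1}\wedge\dlog t$.

\begin{lemma}\label{lem-bertini}
After a general linear change of $x_1,\dots,x_k$, the following holds for every $i$. The function $f|_{W_i}$ is nonzero, and all $w$ over $(W_i,o)$ satisfy
\begin{align*}
w(\vartheta_i)+Bw(t)+k\,w(\fb_i)\ge c\,w(f).
\end{align*}
\end{lemma}
\begin{proof}
Let $r=k-i+1$. The $r$ equations $\ell_1,\dots,\ell_r$ of $W_i$ span a subspace of $\langle x_1,\dots,x_k,t^{2\rho_i}\rangle$. Its orbit under $GL_k$ is dense in the Grassmannian, so we may assume that this subspace is general.

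Let $Y\to X$ be a log resolution of $ft\,\fb_i$, with $\fb_i\OO_Y=\OO_Y(-Z)$. By (F1), the divisor $\Delta=\dv\vartheta+B\dv t-c\dv f$ on $Y$ has coefficients $\ge-1$. The moving parts of the $\ell_j$ belong to a free linear system. By Bertini's theorem their intersection $W'$ is smooth and transversal to all strata of the snc divisor of the resolution. Hence $W'\to W_i$ is birational and $f|_{W_i}\ne0$. Moreover, $\Delta|_{W'}$ has snc support and coefficients $\ge-1$.

The residue of $\vartheta/(\ell_1\cdots\ell_r)$ along $W'$ is $\pm\vartheta_i$. Thus $(\dv\vartheta)|_{W'}=\dv\vartheta_i+rZ|_{W'}$, and the inequality follows because $r\le k$.
\end{proof}

We keep these coordinates and rescale them one after the other. Put $z_l=x_l/t^{2\rho_l}$. For $1\le i\le k+1$ let $X_i$ be the copy of $\Aff^k\times T$ with coordinates
\begin{align*}
z_1,\dots,z_{i-1},\qquad y_l=x_l/t^{\rho_i}\quad(i\le l\le k),\qquad t,
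\end{align*}
and let $O_i$ be its completed local ring at the origin. The natural maps $X_{k+1}\to\dots\to X_1\to X$ preserve the origins. By (F3) and \eqref{eq-small}, $v$ is centred at each of these origins.

\begin{theorem}\label{thm-equations}
For every $1\le i\le k$ there are $h_i\in O_{i+1}$ and $1\le m_i\le M$ such that $h_i\equiv z_i^{m_i}\bmod t$ and
\begin{align*}
v(h_i)\ge\tau_i-M(\rho_1+\dots+\rho_i)\,v(t)\ge\tau_i/2 .
\end{align*}
\end{theorem}
\begin{proof}
The last inequality follows from \eqref{eq-small}. Suppose that $h_1,\dots,h_{i-1}$ are given. Write $z=(z_1,\dots,z_{i-1})$ and $X_i=\Aff^{i-1}\times U$, where $U$ has the coordinates $y_i,\dots,y_k,t$. Let $S=\CC[[y_i,\dots,y_k,t]]$. The $h_l$ and the coordinates of $U$ form a regular sequence in $O_i$. Therefore
\begin{align*}
\mathcal{A}=O_i/(h_1,\dots,h_{i-1})
\end{align*}
is a free $S$-module of rank $R=m_1\cdots m_{i-1}\le M^{k-1}$. The monomials $z^\nu$ with $0\le\nu_l<m_l$ are a basis. For $i=1$ this means $\mathcal{A}=S$ and $R=1$.

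Let $X_i^{m}$ be the $m$-fold fibre product over $U$, and let $f_j$ be the pullback of $f$ from the $j$-th factor. We construct an element of a multiplier ideal on $X_i^{2R}$ and push it down to $S$ with two determinants. The first observation will control the value of the result, and the second one its degree.

\begin{observation}\label{obs-value}
There is a valuation $v_2$, centred at the origin of $X_i^2$, which restricts to $v$ on both factors and satisfies $v_2(\JJ((f_1f_2)^{c'}))\ge\tau_i$ for some $0<c'<c$.
\end{observation}

Extend a frame of $\CC(U)$ by a tuple $a$ of $i-1$ units to a frame of $\CC(X_i)$. On $\CC(U)(a)$, the valuation $v$ is the Gauss extension, which assigns to a polynomial the least value of its coefficients. Let $a'$ be a second tuple of variables. Take the Gauss extension to $\CC(U)(a,a')$ and extend it to an algebraic closure.

All extensions of a valuation to an algebraic closure are conjugate. So $\CC(X_i)$ has two embeddings over $\CC(U)$ into this field which preserve values and send $a$ to $a$ and to $a'$, respectively. The two images $z,z'$ of $z$ are algebraically independent over $\CC(U)$. We obtain a valuation $v_2$ of $\CC(X_i^2)$ for which $a,a'$ are part of a frame.

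Let $\eta=dx_i\wedge\dots\wedge dx_k\wedge\dlog t$ and $\tau'=v(\eta)+Bv(t)$. By (F2), $\tau'\ge\tau_i$. Write $dz=dz_1\wedge\dots\wedge dz_{i-1}$ and $dz\wedge\eta=\psi\dlog a\wedge\eta$. Then (F1) gives
\begin{align*}
v(\psi)=v(dz\wedge\eta)-v(\eta)\le v(\vartheta)-v(\eta)=c-\tau'.
\end{align*}
The form $\eta$ is a regular multiple of $\eta_U=dy_i\wedge\dots\wedge dy_k\wedge dt$, so $v(\eta_U)\le\tau'$. Consequently
\begin{align*}
A(v_2)=2v(\psi)+v(\eta_U)\le2c-\tau_i .
\end{align*}
Every element of $\JJ((f_1f_2)^{c'})$ thus has value greater than $\tau_i-2(c-c')$. Since $v_2$ is discrete, the observation holds for $c'$ close to $c$.

Next, let $W=\Aff^{i-1}\times T\subset X_i$ be the preimage of the curve
\begin{align}\label{eq-arc}
y_i=t^{\rho_i},\qquad y_{i+1}=\dots=y_k=0
\end{align}
in $U$. It maps birationally to $W_i$. Let $W^m\subset X_i^m$ be its fibre power over $T$. For each basis monomial $z^\nu$ we put $u_\nu=t^{b_\nu}z^\nu$, where
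\begin{align*}
b_\nu=\begin{cases}6k\rho_{i-1}&\text{if }|\nu|\ge k,\\ 3k\rho_i&\text{if }|\nu|<k.\end{cases}
\end{align*}
At most $4^{k-1}$ exponents have $|\nu|<k$. Hence
\begin{align}\label{eq-count}
2\sum_\nu b_\nu\le12kM^{k-1}\rho_{i-1}+6k\,4^{k-1}\rho_i\le(1+6k\,4^{k-1})\rho_i\le M\rho_i .
\end{align}

\begin{observation}\label{obs-degree}
Every product $u=u_{\nu^{(1)}}\otimes\dots\otimes u_{\nu^{(m)}}$ belongs to the multiplier ideal of $(f_1\cdots f_m)^{c'}$ on $W^m$.
\end{observation}

Let $w$ lie over the origin of $W$. Substituting $x_l=t^{2\rho_l}z_l$, we get
\begin{align*}
w(\vartheta_i)+Bw(t)\le w(dz\wedge\dlog t)+4\rho_{i-1}w(t).
\end{align*}
We always have $k\,w(\fb_i)\le2k\rho_iw(t)$. If $|\nu|\ge k$, then also $k\,w(\fb_i)\le k\min_{l<i}w(x_l)\le w(z^\nu)+2k\rho_{i-1}w(t)$. For both types of $\nu$, Lemma \ref{lem-bertini} yields
\begin{align}\label{eq-factor}
w(dz\wedge\dlog t)+w(u_\nu)\ge c\,w(f).
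\end{align}
This is also true for the trivial valuation.

Now let $w$ lie over the origin of $W^m$. Either $w(t)>0$ or $w$ is trivial on $\CC(T)$. On each factor we can therefore choose a frame containing $t$, or any transcendence basis containing $t$ if $w$ is trivial on that factor. This gives expressions $dz^{(j)}\wedge\dlog t=\psi_j\dlog a^{(j)}\wedge\dlog t$ with $w(\psi_j)=w(dz^{(j)}\wedge\dlog t)$. It follows that
\begin{align*}
A(w)\ge w(dz^{(1)}\wedge\dots\wedge dz^{(m)}\wedge\dlog t)\ge\sum_jw(\psi_j).
\end{align*}
Summing \eqref{eq-factor} over the factors, we obtain $A(w)+w(u)\ge c\,w(f_1\cdots f_m)$. As $A(w)>0$, the inequality becomes strict when $c$ is replaced by $c'$. This proves the observation.

Take $m=2R$. Choose $u$ so that every $u_\nu$ occurs once among the first $R$ factors and once among the last $R$ factors. By Theorem \ref{thm-mult}(1), $u$ is the restriction of some $G\in\JJ((f_1\cdots f_{2R})^{c'})$ on $X_i^{2R}$. The monomial basis defines an $S$-linear map $\det:\mathcal{A}^{\otimes R}\to S$. We map $G$ to $\mathcal{A}^{\otimes2R}$ and put
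\begin{align*}
g=(\det\otimes\det)(G)\in S .
\end{align*}
On the curve \eqref{eq-arc}, the function $g$ equals $\pm t^{2\sum b_\nu}$.

\begin{claim}
$v(g)\ge\lambda$, where $\lambda=\min\{\tau_i,v(h_1),\dots,v(h_{i-1})\}$.
\end{claim}

Let $\bar V$ be the valuation ring of $v_2$ modulo the elements of value at least $\lambda$. The two projections of $X_i^2$ induce $S$-algebra maps $\xi,\xi':\mathcal{A}\to\bar V$, because the $h_l$ vanish in $\bar V$. We compute the two determinants over $\bar V$.

Since $\xi(1)=1$, we may replace the coordinate function of the basis element $1$ by $\xi$ without changing the determinant. Expansion along this row writes $\det$ as a sum of maps, each of which applies $\xi$ to one tensor factor and a linear form to the other factors. We treat the second determinant in the same way with $\xi'$. Then $\det\otimes\det$ is a sum of maps, each of which factors through a ring homomorphism
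\begin{align*}
\mathcal{A}^{\otimes2R}\to\bar V\otimes_S\mathcal{A}^{\otimes(2R-2)}
\end{align*}
that applies $\xi$ and $\xi'$ to two distinct factors $j$ and $j'$.

We have $G\in\JJ((f_jf_{j'})^{c'})$. By Theorem \ref{thm-mult}(2), this ideal is generated by the pullback of the ideal in Observation \ref{obs-value}. Hence each of these homomorphisms sends $G$ to zero. So $g$ vanishes in $\bar V$, which proves the claim.

It remains to rescale $g$. Let $e$ be the least value of $a\rho_i+b$ over the monomials $y_i^at^b$ that occur in $g$. The restriction of $g$ to \eqref{eq-arc} and the bound \eqref{eq-count} show that such monomials exist and that $e\le M\rho_i$. In $O_{i+1}$ we have $y_i=t^{\rho_i}z_i$, and every $y_l$ with $l>i$ is divisible by $t^{\rho_{i+1}-\rho_i}$. This exponent exceeds $M\rho_i$. Therefore $g=t^eh$, where $h\in O_{i+1}$ is congruent modulo $t$ to a nonzero polynomial $P(z_i)$ of degree at most $M$. The claim and the induction hypothesis give
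\begin{align*}
v(h)\ge\lambda-M\rho_iv(t)\ge\tau_i-M(\rho_1+\dots+\rho_i)\,v(t)>0 .
\end{align*}
Hence $P(0)=0$. Let $m_i$ be the order of $P$ at $0$. Dividing $h$ by the unit $P(z_i)/z_i^{m_i}$ gives $h_i$.
\end{proof}

\subsection{Bounding denominators}\label{sec-denominators}
We now work at the origin $o$ of $\Aff^k\times T$, with coordinates $z_1,\dots,z_k,t$ and $\omega=dz_1\wedge\dots\wedge dz_k\wedge\dlog t$. Let $\fa$ be an $\fm$-primary ideal. Consider a nonzero $\psi\in\OO_o[1/t]$ and a real number $s\ge0$. We call a valuation \emph{optimal} for $(\psi,s)$ if it minimizes
\begin{align}\label{eq-quot}
\frac{w(\psi\omega)-s\,w(\fa)}{w(t)}
\end{align}
among all $w$ over $(\Aff^k\times T,o)$ with $w(t)>0$. This notion does not change if $\psi$ is multiplied by a power of $t$. The \emph{slope} of $w$ is $w(\fa)/w(t)$.

\begin{lemma}\label{lem-denominator}
Suppose that $\fa$ contains functions $H_i\equiv z_i^{d_i}\bmod t$ with $d_i\ge2$ for $1\le i\le k$. Let $v$ be centred at $o$ with $v(\fa)=1$, and let $v$ be optimal for $(1,c)$, where $c<1$. Then there is a rational number $c^*$ with $v(\omega)\le c^*\le c$ whose denominator $D$ satisfies
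\begin{align*}
\varphi(D)\le(d_1-1)\cdots(d_k-1).
\end{align*}
\end{lemma}
\begin{proof}
Choose a log resolution $\pi:Y\to\Aff^k\times T$ of $t\fa$ which is an isomorphism outside $o$ and contains the divisor $E$ of $v$. Write $\fa\OO_Y=\OO_Y(-Z)$, and let $E_j$ be the components of $\dv t$ on $Y$. The minimum of \eqref{eq-quot} is attained by one of the $E_j$.

Suppose that $v$ is optimal for $(\psi,s)$, where $\psi$ is regular and not divisible by $t$. The quotient \eqref{eq-quot} vanishes for the divisor $\{t=0\}$, so its minimum is at most $0$. Hence
\begin{align}\label{eq-gauss}
s\ge v(\psi)+v(\omega)\ge v(\omega)>0 .
\end{align}
For fixed $\psi$, these $s\in[0,c]$ form a closed interval, which depends only on the integers $\ord_{E_j}\psi\ge0$. If it is nonempty, \eqref{eq-gauss} bounds $\ord_E\psi$. The condition imposed by $E_j$ then holds automatically as soon as $\ord_{E_j}\psi$ exceeds a constant. So only finitely many intervals occur.

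Let $c^*$ be the smallest point of their union. Then $v(\omega)\le c^*\le c$. Fix a regular $\psi$, not divisible by $t$, such that $v$ is optimal for $(\psi,c^*)$, and let $\beta\le0$ be the minimum of \eqref{eq-quot}. Put
\begin{align*}
\Delta=\dv\omega-c^*Z-\beta\dv t .
\end{align*}
The intervals above have rational left endpoints, so $c^*$ and $\beta$ are rational.

Let $\Sigma$ be the sum of those $E_j$ whose coefficient in $\Delta$ is an integer, and let $\mathcal{L}=\OO_Y(\lceil\Delta\rceil+\Sigma)$. The nonzero elements of $(\pi_*\mathcal{L})_o$ are the $\psi'\in\OO_o[1/t]$ for which \eqref{eq-quot}, with $s=c^*$, is at least $\beta$ on every $E_j$. Equality holds on $E_j$ exactly if $E_j\subset\Sigma$ and the section $\psi'$ does not vanish identically on $E_j$. Since $\lceil\Delta\rceil=K_Y+\lceil-c^*Z-(\beta+1)\dv t\rceil$, Theorem \ref{thm-mult}(4) shows that $\pi_*\mathcal{L}\to\pi_*(\mathcal{L}|_\Sigma)$ is surjective.

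\begin{case}[1]
The section $\psi$ vanishes on every intersection of two components of $\Sigma$ with different slopes.
\end{case}

Take $\psi$ on the components with the same slope as $E$, and take $0$ on the others. These sections agree on all pairwise intersections, so they glue on the snc divisor $\Sigma$. Lift the result to an element $\psi'$ of $(\pi_*\mathcal{L})_o$. Then $E$ is optimal for $(\psi',c^*)$, and all optimal $E_j$ have the same slope. Therefore $E$ remains optimal when $c^*$ is slightly decreased. This contradicts the choice of $c^*$.

\begin{case}[2]
The section $\psi$ generates $\mathcal{L}$ at the generic point of a component of $E_j\cap E_l$, where $E_j,E_l\subset\Sigma$ have slopes $\theta_1<\theta_2$.
\end{case}

Near this point we have $\dv\psi+\Delta=-E_j-E_l$. Hence all monomial valuations at this point are optimal for $(\psi,c^*)$. Their slopes take every rational value between $\theta_1$ and $\theta_2$.

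Choose a large integer $e$ such that $b=-e\beta$ is an integer. By the prime number theorem there is a prime $p>D$ with $e\theta_1<p<e\theta_2$ and $c^*+1/p<1$. Make the base change $t=u^e$, which multiplies $dz_1\wedge\dots\wedge dz_k\wedge\dlog u$ by the constant $e$ to give $\omega$. Let $\fb=\fa+(u^p)$. Every valuation over the new origin with $w(u)>0$ satisfies
\begin{align*}
w(\psi u^b)+A(w)=w(\psi\omega)-\beta w(t)+w(u)\ge c^*w(\fa)+w(u)\ge(c^*+1/p)\,w(\fb).
\end{align*}
Equality holds for an extension of an optimal valuation of slope $p/e$. If $w(u)=0$, then $w(\fb)=0$. It follows that $\psi u^b\in\JJ(\fb^s)$ exactly for $s<c^*+1/p$. By Theorem \ref{thm-mult}(3), $c^*+1/p$ is a jumping number of a general linear combination $F$ of generators of $\fb$. We include $H_1,\dots,H_k,u^p$ among these generators.

To bound $\mu(F)$, let $H=H_1+\dots+H_k$ and $\mu_0=\prod_i(d_i-1)$. The equations $\partial H/\partial z_1=\dots=\partial H/\partial z_k=0$ define a complete intersection curve $\Gamma$, which meets $\{u=0\}$ with multiplicity $\mu_0$. For a general $\kappa\in\CC$, the order of $\partial H/\partial u+\kappa pu^{p-1}$ on each branch of $\Gamma$ is at most that of $u^{p-1}$. Hence $\mu(H+\kappa u^p)\le(p-1)\mu_0$. By semicontinuity, $F$ has an isolated singularity with $\mu(F)\le(p-1)\mu_0$.

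The denominator of $c^*+1/p$ is $Dp$. Theorem \ref{thm-mono} now gives $\varphi(D)(p-1)\le(p-1)\mu_0$.
\end{proof}

\subsubsection*{Proof of the structure Theorem \ref{thm-structure}}
\begin{proof}
We first consider a $k$-family with slack $\sigma$. Take the functions $h_i$ of Theorem \ref{thm-equations}, and truncate the power series $h_i^{\lceil2/\tau_i\rceil}$ at a high order. We obtain regular functions $H_i$ on $X_{k+1}$ with
\begin{align*}
v(H_i)\ge1,\qquad H_i\equiv z_i^{d_i}\bmod t,\qquad 2\le d_i\le3M/\tau_i .
\end{align*}
Let $\fa=(f,H_1,\dots,H_k,t^N)$ with $Nv(t)\ge1$. This ideal is $\fm$-primary, and $v(\fa)=1$.

Put $B'=B+2(\rho_1+\dots+\rho_k)\le4\rho_k$. By (F1) we have $w(\omega)+B'w(t)\ge c\,w(f)\ge c\,w(\fa)$, with equality throughout for $w=v$. So $v$ is optimal for $(1,c)$, and $v(\omega)=c-B'v(t)\ge c-L_k\sigma/2$. Lemma \ref{lem-denominator} provides a fraction $c^*$ with denominator $D$ such that
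\begin{align}\label{eq-approx}
c-L_k\sigma/2\le c^*\le c,\qquad \varphi(D)\le\frac{(3M)^k}{\tau_1\cdots\tau_k}\le\frac{L_k}{\tau_1\cdots\tau_k}.
\end{align}

We can now choose the numbers $c_k$.
\begin{itemize}
\item For $k=0$ take $c_0=0$.
\item If $1\le k<n$ and $L_k\tau_{k+1}\ge\tau_k$, round $c$ down to a multiple of $1/\lceil1/\tau_k\rceil$. The error is at most $\tau_k$, and the denominator is at most $2/\tau_k$.
\item If $1\le k<n$ and $L_k\tau_{k+1}<\tau_k$, apply \eqref{eq-approx} to the family of Lemma \ref{lem-family}.
\item For $k=n$ the slack can be arbitrarily small. Only finitely many fractions in $[0,1]$ satisfy the second condition in \eqref{eq-approx}. Hence $c$ is one of them, and we take $c_n=c$.\qedhere
\end{itemize}
\end{proof}

\subsubsection*{Proof of the main Theorem \ref{thm-main}}
\begin{proof}
Suppose that $\lct(f)$ lies in the open interval $(\alpha-\eps(n,q),\alpha)$. Truncate $f$ below a large degree $d$ and add a general multiple of $x_1^d+\dots+x_n^d$. By Theorem \ref{thm-trunc}, the threshold $c$ of the new function lies in the same interval. So we may assume that Theorem \ref{thm-structure} applies.

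If an integer $D$ has $r$ distinct prime factors, then $D/\varphi(D)\le r+1$ and $\varphi(D)\ge2^{r-1}$. Hence $D\le\varphi(D)\log(4\varphi(D))$. With $P_k=1/(\tau_1\cdots\tau_k)$ we obtain
\begin{align*}
D_k\le N_k:=L_kP_k\log(4L_kP_k).
\end{align*}
Following \cite{JK}, we stop at the first light tail. Let $\bar k$ be the least index $k\ge0$ with $L_k\tau_{k+1}\le1/(2qN_k)$. We have $\bar k\le n$ because $\tau_{n+1}=0$. Since $c_{\bar k}\le c<\alpha$, the fractions $c_{\bar k}$ and $\alpha$ are distinct, and $\alpha-c_{\bar k}\ge1/(qN_{\bar k})$. Therefore
\begin{align}\label{eq-gap}
\alpha-c\ge\frac{1}{qN_{\bar k}}-L_{\bar k}\tau_{\bar k+1}\ge\frac{1}{2qN_{\bar k}} .
\end{align}

It remains to bound $N_{\bar k}$. Put
\begin{align*}
C=\log\big(2^{168}q\log(2q)\big),\quad p_j=\log(qP_j),\quad l_j=\log L_j=3(j+1)^3,\quad r_j=j+2+\log C .
\end{align*}
Then $\sum_{j\ge0}2^{-j}l_j=156$ and $\sum_{j\ge0}2^{-j-1}r_j=3+\log C$. Furthermore $C\le168\log(2q)$, so that $\log C\le8+\log\log(2q)$.

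\begin{claim}
For $0\le j\le\bar k$ we have $\log(2qN_j)\le p_j+l_j+r_j\le2^jC$.
\end{claim}

Assume this for all $i<j$. For these $i$, the choice of $\bar k$ gives $P_{i+1}=P_i/\tau_{i+1}<2qN_iL_iP_i$. Hence $p_{i+1}\le2p_i+2l_i+r_i$. As $p_0=\log q$ and the $r_i$ increase, we get
\begin{align*}
2^{-j}(p_j+l_j+r_j)\le\log q+\sum_{i\le j}2^{-i}l_i+\sum_{i\ge0}2^{-i-1}r_i\le\log q+159+\log C\le C .
\end{align*}
This is the second inequality of the claim. It implies $\log(4L_jP_j)\le2+l_j+p_j\le2^jC$, and so $\log(2qN_j)\le1+p_j+l_j+j+\log C$. This gives the first inequality.

By the claim and \eqref{eq-gap}, $\alpha-c\ge2^{-2^nC}=\eps(n,q)$. This contradicts our assumption.
\end{proof}

\subsection{Applications}
\subsubsection*{Finite determinacy}
\begin{proof}[Proof of Corollary \ref{cor-jet}]
If $\lct(f)<\alpha$, then Theorems \ref{thm-main} and \ref{thm-trunc} give $\lct(g)\le\alpha-\eps(n,q)+n/d<\alpha$. The converse follows by exchanging $f$ and $g$.
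\end{proof}

\subsubsection*{Local complete intersections}
\begin{proof}[Proof of Corollary \ref{cor-lci}]
Embed $V$ locally into a smooth variety of dimension $n+r$ with $r$ minimal. Let $I$ be its ideal, and let $f$ be a lift of the equation of the divisor. For $r=0$ we can apply Theorem \ref{thm-main} directly, so let $r>0$.

By inversion of adjunction \cite{EM}, the pair $(V,s\dv f)$ is log canonical at the point if and only if $A(w)\ge r\,w(I)+s\,w(f)$ for all $w$ over the ambient germ. Since $I\subset\fm^2$, the blow-up of the point gives $n+r\ge2r$. So the ambient dimension is at most $2n$.

Let $F$ be a general linear combination of generators of $I^{rq}f^{\alpha q}$. By Theorem \ref{thm-mult}(3), we have $c/(\alpha q)\le\lct(F)<1/q$. Theorem \ref{thm-main} yields $(\alpha-c)/(\alpha q)\ge\eps(2n,q)$, and $\alpha q\ge1$.
\end{proof}

\section{Lower Bound}\label{sec-lower}
In this section we bound the reciprocal of the gap from below. The examples are the usual ones (see \cite{Kol08} for $q=1$). They rely on the formula
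\begin{align*}
\lct(x_1^{a_1}+\dots+x_n^{a_n})=\min\Big\{1,\sum_i\frac1{a_i}\Big\}.
\end{align*}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
Let $Q_1=q$ and $Q_{i+1}=Q_i(Q_i+1)$. Then $1/(Q_i+1)=1/Q_i-1/Q_{i+1}$, and therefore
\begin{align*}
\lct(x_1^{Q_1+1}+\dots+x_n^{Q_n+1})=\frac1q-\frac1{Q_{n+1}} .
\end{align*}
The first assertion follows from $Q_{n+1}\ge Q_2^{2^{n-1}}$. For $q=1$ we have $Q_i=S_i-1$, which gives the upper bound on $\Gap_n(1)$. Finally $S_{n+1}-1\ge2^{2^{n-1}}$, and so Theorem \ref{thm-main} gives
\begin{align*}
\Gap_n(1)\ge2^{-168\cdot2^n}\ge(S_{n+1}-1)^{-336}. &\qedhere
\end{align*}
\end{proof}

The same sequence shows that the order in Corollary \ref{cor-jet} has to be doubly exponential. The function $x_1^{Q_1+1}+\dots+x_{n-1}^{Q_{n-1}+1}+x_n^{a}$ has threshold $1/q$ for $a=Q_n$, and a smaller threshold for $a=Q_n+1$. These two functions agree modulo $\fm^{Q_n}$. Hence the least order which decides log canonicity for all functions in $n$ variables is $2^{\Theta(2^n)}$.

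\end{document}
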